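\documentclass[10pt]{article}
\usepackage{amssymb,amsfonts,amsthm,amsmath,fullpage}

\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}{Definition}
\newtheorem{Problem}{Problem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\E}{\mathsf{E}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\relint}{relint}

\begin{document}

\title{Bounds for totally separable packings in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bezdek and L\'angi proved an Oler-type inequality for totally separable translative packings in the plane. We prove a sharp inequality of this type in every dimension $d\le 23$: the number of members of a totally separable packing of translates of a convex body of minimal width one is at most the sum of the intrinsic volumes of the convex hull of the translation vectors. We also find all cases of equality. It follows that the cubic lattice gives a densest totally separable ball packing for $d\le 23$, which was known for $d\le3$, and that Wills' conjecture on lattice points holds for $d\le23$. A conjecture of Bezdek on totally separable ball packings in a cube turns out to be true for $d\le 23$ and false for $d\ge5000$. Finally, we show that the largest density of totally separable ball packings tends to zero faster than exponentially in $d$.
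\end{abstract}

\section{Introduction}\label{intro}

This paper connects totally separable packings with the Wills functional of the geometry of numbers. A packing of convex bodies in $\R^d$ is \emph{totally separable} if every two of its members lie on opposite sides of a hyperplane that meets the interior of no member. The notion is due to G. Fejes T\'oth and L. Fejes T\'oth \cite{FeFe}, who solved the density problem for centrally symmetric plane domains. We write $\delta_{sep}(K)$ for the supremum of the upper densities of totally separable packings of translates of $K$. The unit ball of $\R^d$ is $\BB^d$, and its volume is $\kappa_d$.

Bezdek and L\'angi \cite{BL} found the following counterpart of Oler's inequality \cite{Oler}. Let $\{x+K:x\in X\}$ be a totally separable packing of $n$ translates of a plane convex body $K$, and let $\Pi$ be a simple closed polygon, or a limit of such polygons, that has its vertices in $X$ and bounds a region $\Pi^*\supseteq X$. Then
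\begin{equation}\label{eq:BL}
\frac{\area(\Pi^*)}{\area(\square(K))}+\frac{M_K(\Pi)}{4}+1\ge n .
\end{equation}
Here $\square(K)$ is a smallest parallelogram containing $K$, and $M_K$ is length in the norm with unit ball $\frac12(K-K)$. This determines $\delta_{sep}(K)$ in the plane.

In $\R^3$, Kert\'esz \cite{Ke} proved that a cube containing a totally separable packing of $n$ balls of unit diameter has volume at least $n$, whence $\delta_{sep}(\BB^3)=\pi/6$. Bezdek \cite[Conjecture 1]{Be} conjectured that the statement about cubes holds for all $d\ge4$, and consequently that $\delta_{sep}(\BB^d)=2^{-d}\kappa_d$. To our knowledge no case $d\ge 4$ has been settled, and no sharp version of (\ref{eq:BL}) has been known for balls even when $d=3$. For a survey see \cite{survey}.

The \emph{Wills functional} of a non-empty compact convex set $C\subset\R^d$ is the sum of its intrinsic volumes. By a formula of Hadwiger \cite{Ha75},
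\begin{equation}\label{eq:W}
W(C)=\sum_{k=0}^dV_k(C)=\int_{\R^d}e^{-\pi\dist(x,C)^2}dx .
\end{equation}
It is a strictly increasing valuation that does not depend on the dimension of the ambient space, and its value on a rectangular box with edges $a_i$ is $\prod(1+a_i)$. For disks of unit diameter and convex $\Pi$, inequality (\ref{eq:BL}) reads $W(\conv X)\ge n$, and it is in this form that we extend it. Wills \cite{Wi} conjectured that $W(C)\ge|C\cap\Z^d|$. Overhagen \cite{Ov} proved this for $d=3$, while Hadwiger \cite{Ha79} disproved it for $d\ge441$, and Betke and Henk \cite{BH} for $d\ge207$. Since subsets of $\Z^d$ give totally separable ball packings, some restriction on the dimension is unavoidable.

In Section~\ref{1} we prove $W(\conv X)\ge n$ for $d\le23$. In Section~\ref{2} we deduce the conjectures of Bezdek and Wills in these dimensions. In Section~\ref{3} we disprove Bezdek's statement about cubes for large $d$. We do not determine $\delta_{sep}(\BB^d)$ for $d\ge24$, but in Section~\ref{4} we show that $\delta_{sep}(\BB^d)^{1/d}\to0$. The Appendix lists what remains open.

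\section{An Oler-type inequality in dimensions at most 23}\label{1}

As in \cite{BL}, only successive cuts are needed, so we work under a weaker hypothesis than total separability.

\begin{Definition}
A finite set $X\subset\R^d$ is \emph{splittable} if it is a single point or, recursively, if it is the union of two non-empty splittable sets $X_1,X_2$ for which there are a unit vector $u$ and a number $c$ with $\ip ux\le c$ on $X_1$ and $\ip ux\ge c+1$ on $X_2$. A \emph{block} is a congruent copy of $\prod_{i=1}^d\{0,1,\dots,k_i\}$, where the $k_i$ are non-negative integers.
\end{Definition}

\begin{Theorem}\label{thm:main}
Let $d\le23$, let $K\subset\R^d$ be a convex body of minimal width at least one, and let $\{x+K:x\in X\}$ be a totally separable packing of $n\ge1$ translates of $K$. More generally, let $X$ be any splittable set of $n$ points of $\R^d$. Then $C=\conv X$ satisfies
\begin{equation}\label{eq:main}
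V_d(C)+V_{d-1}(C)+\dots+V_1(C)+1\ge n,
\end{equation}
with equality if and only if $X$ is a block.
\end{Theorem}

\begin{Remark}
If a hyperplane with unit normal $u$ separates $x+K$ from $x'+K$, then $|\ip u{x-x'}|$ is at least the width of $K$ in the direction $u$. Hence, by induction, the first hypothesis of Theorem~\ref{thm:main} implies the second.
\end{Remark}

\begin{Remark}
The induction below follows the scheme of \cite{BL}. Its step is a superadditivity property of $W$, of a kind already considered by Hadwiger \cite{Ha75}. Lemma~\ref{lem:concave} strengthens the log-concavity of $W$, proved by Alonso-Guti\'errez, Hern\'andez Cifre and Yepes Nicol\'as \cite{AHY}, who also showed that $W^{1/m}$ need not be concave in $\R^m$. Lemma~\ref{lem:slice} with $1$ in place of $\Phi$ is Hadwiger's inequality \cite[(2.4)]{Ha75}.
\end{Remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\chi_k$ be the length of a standard Gaussian vector of $\R^k$, and let $\mu_k=\E\chi_k$. For $k\ge2$ we have
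\begin{equation}\label{eq:mu}
\mu_k^2=2\pi\frac{\kappa_{k-2}^2}{\kappa_{k-1}^2}=\frac{k\kappa_k\kappa_{k-2}}{\kappa_{k-1}^2}\ge k-\frac12 .
\end{equation}
Indeed, $\mu_{k+2}=\frac{k+1}{k}\mu_k$ shows that $\mu_k^2/(k-\frac12)$ decreases when $k$ is replaced by $k+2$, and its limit is $1$.

\begin{Lemma}\label{lem:concave}
For non-empty compact convex sets $C_0,C_1\subset\R^m$, $m\ge2$, the function $W((1-t)C_0+tC_1)^{1/(2m-1)}$ is concave on $[0,1]$.
\end{Lemma}

\begin{proof}
We use three results of Br\"and\'en and Huh \cite[Sections 2 and 4.1]{BrHu}. A homogeneous polynomial of degree $N\ge2$ with non-negative coefficients is Lorentzian if and only if its support is M-convex and each of its partial derivatives of order $N-2$ is a quadratic form with at most one positive eigenvalue. The $N$th root of such a polynomial is concave on the positive orthant. Volume polynomials of compact convex sets are Lorentzian.

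Put $f_j=j!\,\kappa_jV_{m-j}(xC_0+yC_1)$ and $c_j=\frac{(m-1+j)!}{j!\,\kappa_j}$, and consider
\[
f=\vol(xC_0+yC_1+s\BB^m)=\sum_{j=0}^mf_j\frac{s^j}{j!},\qquad
F=\sum_{j=0}^mc_jf_j\frac{s^{m-1+j}}{(m-1+j)!}.
\]
As $F$ has degree $2m-1$ and $F(x,y,1)=W(xC_0+yC_1)$, it suffices to show that $F$ is Lorentzian. Its support is a translate of that of $f$, so it is M-convex. By (\ref{eq:mu}), for $2\le k\le m$,
\begin{equation}\label{eq:c}
\frac{c_{k-2}c_k}{c_{k-1}^2}=\frac{m+k-1}{m+k-2}\cdot\frac{k-1}{\mu_k^2}\le\frac{m+k-1}{m+k-2}\cdot\frac{2k-2}{2k-1}\le1 .
\end{equation}
Let $Q=\partial_x^\alpha\partial_y^\beta\partial_s^{m-1+j}F$ be a derivative of order $2m-3$. If $j<0$, then $Q$ is $s$ times a linear form, and so has at most one positive eigenvalue. If $j\ge0$, write $\partial_x^\alpha\partial_y^\beta\partial_s^jf=q_0+q_1s+q_2s^2$, where $q_2\ge0$ is a constant. With $s'=c_{j+1}s/c_j$, inequality (\ref{eq:c}) gives
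\[
Q=c_jq_0+c_{j+1}q_1s+c_{j+2}q_2s^2\le c_j(q_0+q_1s'+q_2s'^2).
\]
The last form has at most one positive eigenvalue, and hence so does $Q$.
\end{proof}

Next, define
\[
G(p)=e^{-p^2/4\pi}+p\int_0^{p/2\pi}e^{-\pi z^2}dz,\qquad \Phi(p)=\E G(p\chi_m/\mu_m).
\]
We have $G'(p)=\int_0^{p/2\pi}e^{-\pi z^2}dz$. Thus $G$ and $\Phi$ are smooth, even and strictly convex, equal $1$ at $0$, and are asymptotic to $p/2$ as $p\to\infty$. Moreover,
\begin{equation}\label{eq:Phi}
\Phi(p)-p\Phi'(p)=\E\exp\Big(-\frac{p^2\chi_m^2}{4\pi\mu_m^2}\Big)=\Big(1+\frac{p^2}{2\pi\mu_m^2}\Big)^{-m/2}.
\end{equation}

\begin{Lemma}\label{lem:slice}
Let $S\subset\R^m\times[0,1]$ be a convex polytope whose sections $S_t=\{y:(y,t)\in S\}$, $0\le t\le1$, are non-empty. Put $w(t)=W(S_t)$ and $v_y(t)=e^{-\pi\dist(y,S_t)^2}$. Let $P_t=v_Y'(t)/v_Y(t)$, where $Y$ is a random point with density $y\mapsto v_y(t)/w(t)$. Then
\begin{equation}\label{eq:slice}
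W(S)-\frac{w(0)+w(1)}2=\int_0^1w(t)\E G(P_t)\,dt\ge\int_0^1w\,\Phi\Big(\frac{w'}w\Big)dt .
\end{equation}
\end{Lemma}

\begin{proof}
At the point $(y,z)$, the integrand in (\ref{eq:W}) for $W(S)$ is $\max_tv_y(t)e^{-\pi(z-t)^2}$. Fix $y$. The function $v=v_y$ is positive, Lipschitz and log-concave. Suppose first that it is smooth, and let $p=v'/v$. The maximum is attained at $t$ when $z=t-p(t)/2\pi$, at $0$ when $z\le-p(0)/2\pi$, and at $1$ when $z\ge1-p(1)/2\pi$. So the integral over $z$ is
\[
v(0)\big(\tfrac12-G'(p(0))\big)+v(1)\big(\tfrac12+G'(p(1))\big)+\int_0^1v\,\big(e^{-p^2/4\pi}-G''(p)p'\big)dt .
\]
Integration by parts turns this into $\frac12(v(0)+v(1))+\int_0^1vG(p)\,dt$, and this formula extends to non-smooth $v$ by approximation. Integrating over $y$ gives the equality in (\ref{eq:slice}).

Let $t$ be different from the heights of the vertices of $S$. For a face $F$ of $S_t$, let $N_F$ be its normal cone, of dimension $k=m-\dim F$. The sets $\relint F+\relint N_F$ partition $\R^m$ up to a null set. For $\tau$ near $t$, the polytope $S_\tau$ has the same normal fan as $S_t$, and the affine hull of its face corresponding to $F$ moves with a constant velocity $e_F\perp F$. So if $Y=x+\nu$ with $x\in\relint F$ and $\nu\in\relint N_F$, then $P_t=2\pi\ip{\nu}{e_F}$.

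Given $F$, the vector $\nu$ has density proportional to $e^{-\pi|\nu|^2}$ on $N_F$. Hence $\sqrt{2\pi}|\nu|$ is distributed as $\chi_k$ and is independent of the direction of $\nu$. Projecting a Gaussian vector of $\R^m$ to $\R^k$ shows that $\chi_k$ is distributed as $\chi_m$ times an independent factor. (If $k=0$, then $P_t=0$.) Mixing over $F$, we see that $P_t$ is distributed as $P'\chi_m/\mu_m$, where $P'$ is independent of $\chi_m$. Here $\E P'=\E P_t=w'(t)/w(t)$. By Jensen's inequality, $\E G(P_t)=\E\Phi(P')\ge\Phi(w'(t)/w(t))$.
\end{proof}

For the rest of the proof, $m=22$.

\begin{Lemma}\label{lem:num}
For $p>0$ we have $\Phi(p)>\frac p2+g(p)$, where $g(p)=p\sum_{j\ge1}\big(1-\frac{jp}{43}\big)_+^{42}$.
\end{Lemma}

\begin{proof}
Let $b=2\pi\mu_{22}^2=(\pi\cdot21!!/20!!)^2=135.1249\ldots$, so that $135.12<b<\frac{1081}8$. Set
\[
h(p)=g(p)-pg'(p)=\frac{42}{43}p^2\sum_{j\ge1}j\Big(1-\frac{jp}{43}\Big)_+^{41},\qquad
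\rho(p)=h(p)\Big(1+\frac{p^2}b\Big)^{11}.
\]
With $x=43/p$, the difference equation of the Bernoulli polynomials gives
\begin{equation}\label{eq:g}
g(p)=\frac{B_{43}(x)-B_{43}(\{x\})}{x^{43}}=1-\frac p2+\sum_{k=1}^{21}\binom{43}{2k}\frac{B_{2k}}{x^{2k}}-\frac{B_{43}(\{x\})}{x^{43}},
\end{equation}
where $\{x\}$ is the fractional part. Thus $D(p)=(\Phi(p)-\frac p2-g(p))/p$ tends to $0$ both at $0$ and at $\infty$. By (\ref{eq:Phi}), $D'$ has the sign of $\rho-1$. Also, $\rho=0$ on $[43,\infty)$. So $D>0$ follows if $\rho>1$ on $(0,5]$ and $\rho$ is non-increasing on $[5,43)$.

\emph{Case 1:} $0<p\le5$.\\
Put $z=p^2/25\in(0,1]$. By (\ref{eq:g}),
\[
h(p)=1+\sum_{k=1}^{21}(-1)^kA_kz^k+\varepsilon,\qquad A_k=(2k-1)\binom{43}{2k}|B_{2k}|\Big(\frac5{43}\Big)^{2k},
\]
where $\varepsilon=42x^{-43}B_{43}(\{x\})-43x^{-42}B_{42}(\{x\})$. The Fourier bound $|B_n(\{x\})|\le3\,n!/(2\pi)^n$, $n\ge3$, gives $|\varepsilon|\le6\cdot43!\,(2\pi x)^{-42}<10^{-19}z^{21}$. To nine decimals, $A_1,\dots,A_{12}$ are
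\[
\begin{array}{llllll}
2.034883721,&2.256090659,&1.793937497,&1.130791862,&0.590720465,&0.260924349,\\
0.098199963,&0.031509293,&0.008585623,&0.001971832,&0.000377684,&0.000059502.
\end{array}
\]
From $|B_{2k}|=2\zeta(2k)(2k)!/(2\pi)^{2k}$ we get $A_{k+1}<A_k/2$ for $12\le k\le20$. So the terms with $k\ge12$ and $\varepsilon$ have a positive sum, and
\[
\rho(p)\ge\Big(1+\sum_{k=1}^{11}(-1)^kA_kz^k\Big)\Big(1+\frac{200}{1081}z\Big)^{11}=:1+\sum_{k=1}^{22}r_kz^k .
\]
Multiplying out, we find
\[
\begin{array}{c|rrrrrrrrr}
k&1&2&3&4&5&6&7&8&9\\
\lfloor10^6r_k\rfloor&268&-2551&11515&-12396&4094&104&-629&227&-3\\ \hline
k&10&11&12&13&14&15&16&17&18,\dots,22\\
\lfloor10^6r_k\rfloor&-24&6&-59&-115&-98&-50&-17&-4&-1
\end{array}
\]
All partial sums of these integers starting from $k=6$ are at least $-667$. By Abel summation, $10^6\sum_{k\ge6}r_kz^k\ge-667z^5$. Hence, with $y=1-z$,
\begin{align*}
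10^6(\rho(p)-1)/z&\ge268-2551z+11515z^2-12396z^3+3427z^4\\
&=y^2(268y^2-1479yz+5470z^2)+4053yz^3+263z^4 .
\end{align*}
This is positive because $1479^2<4\cdot268\cdot5470$.

\emph{Case 2:} $p=5+q$, where $0\le q<38$.\\
Let $T=\sum_{j\ge2}T_j$, where $T_j=j\big((43-jp)_+/(43-p)\big)^{41}$. Then $\rho'/\rho\le\lambda+T'/(1+T)$, where
\[
\lambda=\frac2p-\frac{41}{43-p}+\frac{22p}{135.12+p^2}
=\frac{244.52-365.16q+57q^2-65q^3}{p(43-p)(135.12+p^2)} .
\]
As $57q-65q^2\le12.5$, the last numerator is at most $245(1-1.435q)$. Wherever $T_j>0$,
\[
-\frac{T_j'}{T_j}=\frac{41\cdot43(j-1)}{(43-jp)(43-p)}\ge\frac{1763}{33\cdot38}>1.4 .
\]
So $\rho'\le0$ if $1.435q\ge1$. Otherwise $q<0.7$, the denominator of $\lambda$ exceeds $30400$, and $\lambda\le0.0081(1-1.435q)$. Since $0.0061<T_2(5)<0.0062$, in this range we also have
\[
0.0062>T_2(p)\ge T_2(5)(1-0.035q)^{41}\ge0.0061(1-1.435q).
\]
Therefore $-T'/(1+T)\ge1.4\,T_2/(1+T_2)\ge0.0084(1-1.435q)\ge\lambda$, and again $\rho'\le0$.
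\end{proof}

\begin{Lemma}\label{lem:slab}
If $S\subset\R^{22}\times[0,1]$ is as in Lemma~\ref{lem:slice}, then $W(S)\ge W(S_0)+W(S_1)$. Equality implies $S=S_0\times[0,1]$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{lem:concave} and the convexity of $S$, the function $w^{1/43}$ is concave. Thus
\[
w(t)\ge v(t):=\big((1-t)w(0)^{1/43}+tw(1)^{1/43}\big)^{43}.
\]
If $w(0)=w(1)$, the inequality follows from (\ref{eq:slice}) and $G\ge1$. Equality then forces $P_t=0$ almost surely for almost all $t$, so $S_t$ does not depend on $t$.

Otherwise we may assume that $w(0)<w(1)$, so $v(t)=a(c+t)^{43}$ with $a,c>0$. Let $q=v'/v=43/(c+t)$. By convexity,
\[
w\,\Phi(w'/w)\ge w\big(\Phi(q)-q\Phi'(q)\big)+w'\Phi'(q),
\]
with equality when $w$ is replaced by $v$. Subtracting and integrating by parts, we get
\[
\int_0^1w\,\Phi(w'/w)\,dt-\int_0^1v\,\Phi(q)\,dt\ge\int_0^1(w-v)\big(\Phi(q)-q\Phi'(q)-\Phi''(q)q'\big)dt\ge0,
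\]
by (\ref{eq:Phi}) and $q'<0$. Finally, Lemma~\ref{lem:num} gives
\[
\int_0^1v\,\Phi(q)\,dt>\frac{v(1)-v(0)}2+a\sum_{j\ge1}\int_0^143(c+t-j)_+^{42}dt=\frac{v(0)+v(1)}2,
\]
because the sum telescopes to $c^{43}$. Now (\ref{eq:slice}) yields $W(S)>w(0)+w(1)$.
\end{proof}

We now prove (\ref{eq:main}) by induction on $n$, regarding $X$ as a subset of $\R^{23}$. The case $n=1$ is clear. For $n>1$, take $X_1,X_2,u,c$ as in the definition. The hyperplanes $\ip ux=c$ and $\ip ux=c+1$ meet $C$ in non-empty polytopes $F_1$ and $F_2$. They divide $C$ into $C_1\supseteq X_1$, a middle part $S$, and $C_2\supseteq X_2$. Since $W$ is an increasing valuation, Lemma~\ref{lem:slab} and the induction hypothesis give
\[
W(C)=W(C_1)+W(C_2)+W(S)-W(F_1)-W(F_2)\ge W(\conv X_1)+W(\conv X_2)\ge n .
\]

Blocks clearly give equality. Conversely, equality implies that $C_i=\conv X_i$, that $S=F_1+[o,u]$ and, by induction, that $X_1,X_2$ are blocks. Convexity then forces $C\subset F_1+\R u$. As $F_i$ is a face of the box $C_i$, every edge of $C_i$ not parallel to $F_i$ is parallel to $u$. So $X_1$ and $X_2$ consist of consecutive layers of the unit grid of the box $F_1$, and $X$ is a block.
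\end{proof}

\begin{Remark}\label{rem:24}
The dimension in Lemma~\ref{lem:slab} cannot be increased. The equality in (\ref{eq:slice}) holds, with the same proof, for the cone with sections $S_t=t\varepsilon\BB^m$. For this cone, $\E G(P_t)=1+m\varepsilon^2/2+o(\varepsilon^2)$. As $V_2(\BB^m)=\pi(m-1)$, we obtain
\[
W(S)-W(S_0)-W(S_1)=\Big(\frac m2-\frac{\pi(m-1)}6\Big)\varepsilon^2+o(\varepsilon^2).
\]
The coefficient is negative when $m>\pi/(\pi-3)=22.18\ldots$, and the cone can be approximated by polytopes.
\end{Remark}

\section{On the densest totally separable packings in dimensions at most 23}\label{2}

For balls, the next statement is Bezdek's conjecture for $4\le d\le23$.

\begin{Theorem}\label{thm:density}
Let $d\le23$, and let $K\subset\R^d$ be a convex body of minimal width one. A rectangular box containing a totally separable packing of $n$ translates of $K$ has volume at least $n$. Furthermore, $\delta_{sep}(K)\le\vol(K)$, with equality if $K$ lies in a unit cube. In particular,
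\[
\delta_{sep}(\BB^d)=2^{-d}\kappa_d .
\]
\end{Theorem}

\begin{proof}
If the box has edges $a_i$, then the translation vectors lie in a box with edges $a_i-1$, whose Wills functional is $\prod a_i$. So the first claim follows from Theorem~\ref{thm:main}. Similarly, at most $W(R\BB^d-K)=(1+o(1))\kappa_dR^d$ members of a totally separable packing meet $R\BB^d$, which gives $\delta_{sep}(K)\le\vol(K)$. If $K\subseteq[0,1]^d$, then $K+\Z^d$ attains this bound.
\end{proof}

\begin{Remark}
Since $\delta_{sep}$ is affinely invariant, Theorem~\ref{thm:density} determines it, for $d\le23$, for all affine images of bodies of constant width and of $\ell_p$-balls with $p\ge2$. Four alternate vertices of $[0,1]^3$ span a tetrahedron of minimal width one, so $\delta_{sep}(K)=\frac13$ for every tetrahedron $K$.
\end{Remark}

Every non-empty finite subset of $\Z^d$ is splittable, so Theorem~\ref{thm:main} also gives Wills' conjecture in our range.

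\begin{Corollary}
If $d\le23$, then $|C\cap\Z^d|\le W(C)$ for every convex body $C\subset\R^d$.
\end{Corollary}

\section{On totally separable ball packings in a cube of large dimension}\label{3}

In high dimensions, the statement of Bezdek's conjecture about cubes fails by a superexponential factor.

\begin{Theorem}\label{thm:cube}
If $d\ge5000$, then the cube $[-1,1]^d$ contains a totally separable packing of at least $(\sqrt d/17.5)^{d/2}>2^d$ balls of unit diameter.
\end{Theorem}

\begin{proof}
Let $r=d^{1/4}+2/d$. A maximal subset of $[-\frac12,\frac12]^d$ with mutual distances at least $r$ has at least $1/(\kappa_dr^d)\ge(d/2\pi er^2)^{d/2}$ points. Move each point towards the origin, by less than $1/d$, until its norm is an integer multiple of $1/d$. At most $d^{3/2}$ norms occur. So some sphere about the origin, of radius $R\le\sqrt d/2$, contains a set $X\subset[-\frac12,\frac12]^d$ with mutual distances at least $d^{1/4}$ and
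\[
|X|\ge d^{-3/2}(\sqrt d/17.1)^{d/2}\ge(\sqrt d/17.5)^{d/2}.
\]
For distinct $x,y\in X$ we have $\ip{x/R}y=R-|x-y|^2/2R\le R-1$. Thus the hyperplane $\ip{x/R}{\cdot}=R-\frac12$ separates $x+\frac12\BB^d$ from all the other balls $y+\frac12\BB^d$ at once.
\end{proof}

\section{On the density of totally separable ball packings in large dimensions}\label{4}

Repeating the above packing periodically does not preserve total separability, and infinite packings obey a much stronger bound. Unrestricted ball packings reach density $2^{-d}$, so the next theorem cannot follow from estimates for them.

\begin{Theorem}\label{thm:high}
For all sufficiently large $d$, we have $\delta_{sep}(\BB^d)\le(\log d)^{-d/7}$.
\end{Theorem}

We write $H$ for differential entropy and $D(\cdot\|\cdot)$ for relative entropy, and use the Gibbs principle $\log\E_\mu e^f=\max_\nu(\E_\nu f-D(\nu\|\mu))$. Let $x$ be a random point with finitely many values, $Z$ an independent standard Gaussian vector, and $\rho_t$ the density of $Y_t=x+\sqrt tZ$. Then $\nabla\log\rho_t(Y_t)=-\E(Z\mid Y_t)/\sqrt t$, and $J(t)=\E|\nabla\log\rho_t(Y_t)|^2$ satisfies the classical identities (see \cite{Vi})
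\begin{equation}\label{eq:heat}
2\frac{d}{dt}H(Y_t)=J(t),\qquad J'(t)=-\E\|\nabla^2\log\rho_t(Y_t)\|_{HS}^2 .
\end{equation}

\begin{proof}
Throughout, $d$ is large and $C$ denotes absolute constants. Put
\[
L=(\log d)^{1/7},\qquad\eta=\frac1{256L^2},\qquad R=e^{\sqrt d},\qquad t_0=\frac1d,\qquad t_1=\frac{R^2}d .
\]
Suppose that some totally separable packing of unit balls has upper density greater than $L^{-d}$. By averaging, some ball of radius $R$ contains a set $X_0$ of at least $(R/L)^d$ centers. Choose a finite family $\mathcal H$ of affine functions $\ell=\ip u\cdot-c$, $|u|=1$, such that $|\ell|\ge1$ on $X_0$, and such that for all distinct $x,x'\in X_0$ some $\ell\in\mathcal H$ has $\ell(x)<0<\ell(x')$. We take $\mathcal H=-\mathcal H$.

\emph{Step 1: A well spread family of hyperplanes near a center.}\\
Let $X$ consist of those $x\in X_0$ whose cell in the arrangement $\mathcal H$ covers at most half of $x+4L\BB^d$. The cells are disjoint, so $|X_0\setminus X|\le2(2R/4L)^d$. Hence $|X|\ge\frac12(R/L)^d$.

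Fix $x\in X$. For all $\theta$ in a set $\Omega$ forming at least half of the unit sphere, we can choose $\ell_\theta\in\mathcal H$ with $\ell_\theta(x)\le-1$ and $\ell_\theta(x+4L\theta)\ge0$. Then $|\ell_\theta(x)|\le4L$, and the gradient $u_\theta$ of $\ell_\theta$ satisfies $\ip{u_\theta}\theta\ge1/(4L)$. Let $\mu^0$ be the law of $\ell_\theta$ for $\theta$ uniform in $\Omega$.

Following the usual energy increment method, let $\mu=\mu_x$ maximize $\eta d\,|\E_\nu u|^2-D(\nu\|\mu^0)$ over probability measures $\nu$, and put $\bar u=\E_\mu u$. Clearly $D(\mu\|\mu^0)\le\eta d$. By convexity of the square, $\mu$ also maximizes $2\eta d\ip{\bar u}{\E_\nu u}-D(\nu\|\mu^0)$. So $\mu$ is proportional to $e^{2\eta d\ip{\bar u}u}\mu^0$, and for all $\nu$
\[
D(\nu\|\mu)=D(\nu\|\mu^0)-D(\mu\|\mu^0)-2\eta d\ip{\bar u}{\E_\nu u-\bar u}\ge\eta d\,|\E_\nu u-\bar u|^2 .
\]
By the Gibbs principle, $\E_\mu e^{\ip v{u-\bar u}}\le e^{|v|^2/4\eta d}$ for all $v$. Averaging over Gaussian multiples of a unit vector $v$ gives $\E_\mu e^{\eta d\ip v{u-\bar u}^2/2}\le\sqrt2$. Using the Gibbs principle again,
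\begin{equation}\label{eq:subg}
\E_\nu\ip v{u-\bar u}^2\le\frac{2(D(\nu\|\mu)+1)}{\eta d}|v|^2\quad\text{for all $\nu$ and $v$.}
\end{equation}
Now give $\theta$ the density $\frac{d\mu}{d\mu^0}(\ell_\theta)$ on $\Omega$. Its relative entropy with respect to the uniform measure $\sigma$ on the sphere is at most $\eta d+\log2\le2\eta d$. As $\E_\sigma e^{\ip v\theta}\le e^{|v|^2/2d}$, we get $|\E\theta|\le2\sqrt\eta=1/(8L)$. Hence $1/(4L)\le\E\ip{u_\theta}\theta\le1/(8L)+\sqrt{1-|\bar u|^2}$, and so
\begin{equation}\label{eq:mean}
|\bar u|\le1-2\eta .
\end{equation}

\emph{Step 2: A second center.}\\
Let $x_0$ be uniform in $X$, and let $Y_t=x_0+\sqrt tZ$. A ball of radius $r$ contains at most $(r+1)^d$ centers, so $\rho_{t_0}\le C^dd^{d/2}/|X|$. Comparison with a Gaussian gives $H(Y_{t_1})\le\frac d2\log(4\pi et_1)$. Therefore
\begin{equation}\label{eq:budget}
\int_{t_0}^{t_1}J(t)\,dt=2H(Y_{t_1})-2H(Y_{t_0})\le Cd\log L .
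\end{equation}
Thus some $s\in[1,t_1/2]$ has $sJ(s)\le C\sqrt d\log L$. As $J$ is positive and decreasing, some $T\in[s,2s]$ has $TJ(T)+T^2|J'(T)|\le C\sqrt d\log L$.

Let $y=Y_T$, and let $x$ be a conditionally independent copy of $x_0$ given $y$. From now on, $\mu=\mu_{x_0}$. We have
\[
\E\big((x-y)\otimes(x-y)\mid y\big)=T\,\mathrm{Id}+T^2\big(\nabla^2\log\rho_T+\nabla\log\rho_T\otimes\nabla\log\rho_T\big)(y).
\]
By (\ref{eq:heat}), the expected operator norm of this matrix is at most $CT\sqrt d\log L$. Writing $\ell(x)=\ell(x_0)+\ip u{y-x_0}+\ip u{x-y}$, we conclude that
\begin{equation}\label{eq:start}
\E\int\ell(x)^2d\mu(\ell)\le3\big(16L^2+T+CT\sqrt d\log L\big)\le Td^{3/5}.
\end{equation}

Let $Y'_t=x+\sqrt tZ'$, with a new Gaussian vector $Z'$. Its conditional density given $(y,x_0)$ depends only on $y$. Let $\xi_t$ be the logarithmic gradient of this density at $Y_t'$. Then $\xi_t=-\E(Z'\mid Y'_t,y,x_0)/\sqrt t$, and
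\begin{equation}\label{eq:xi}
\E\ip{\bar u}{\xi_t}^2\le\frac1t,\qquad\int_{t_0}^T\E|\xi_t|^2dt\le Cd\log L .
\end{equation}
To see the second inequality, note that the integral is $2H(Y'_T\mid y)-2H(Y'_{t_0}\mid y)$. As $Y_T'-y$ is Gaussian, $H(Y'_T\mid y)\le\frac d2\log(4\pi eT)$. The mutual information of $Y'_{t_0}$ and $y$ is at most that of $x$ and $y$, so $H(Y'_{t_0}\mid y)\ge H(Y_{t_0})-H(Y_T)+\frac d2\log(2\pi eT)$. Now apply (\ref{eq:budget}).

\emph{Step 3: The distance of the second center from the hyperplanes.}\\
Define
\[
P(t,z)=-\log\int e^{-\ell(z)^2/2t}d\mu(\ell)\ge0 .
\]
Let $\nu$ be the probability measure $e^{P-\ell(z)^2/2t}\mu$, and let $a=(\E_\nu\ell(z)^2)^{1/2}/t$. Then $D(\nu\|\mu)\le P$, and
\[
\partial_tP=-\frac{a^2}2,\qquad\nabla P=\frac{\E_\nu(\ell(z)u)}t,\qquad\Delta P=\frac1t-a^2+|\nabla P|^2 .
\]
By (\ref{eq:subg}) and the Cauchy--Schwarz inequality, for every $v$,
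\begin{equation}\label{eq:grad}
|\ip{\nabla P}v|\le a\Big(|\ip{\bar u}v|+|v|\sqrt{2(P+1)/(\eta d)}\Big).
\end{equation}
Together with (\ref{eq:mean}), this gives $|\nabla P|^2\le(1-\eta)a^2$ wherever $P\le d^{7/8}$.

Let $\psi(0)=0$ and $\psi'(r)=\big((d^{3/4}+r)^{-1}-d^{-7/8}\big)_+$. Then $\psi$ is concave, $\psi'\le d^{-3/4}$, $(r+1)\psi'(r)\le1$, and $\psi'(r)=0$ for $r\ge d^{7/8}$. Evaluating all functions at $(t,Y'_t)$, put
\[
M=\E\psi(P),\quad I=\E\psi'(P)a^2,\quad\Theta=\E\psi'(P)\ip{\nabla P}{\xi_t},\quad U=\frac{d^{-3/4}}t+\frac{2\E|\xi_t|^2}{\eta d}.
\]
Integration by parts, conditionally on $(y,x_0)$, gives $\E\Delta(\psi\circ P)=-\Theta$. So the heat equation yields $-M'=\frac12(I+\Theta)$, while the concavity of $\psi$ yields
\[
-\Theta\le\E\psi'(P)\Delta P\le U-\eta I .
\]
By (\ref{eq:grad}), (\ref{eq:xi}) and the Cauchy--Schwarz inequality, $\Theta\le\sqrt{2IU}\le\eta I/2+U/\eta$. It follows that $I\le4U/\eta^2$ and $-M'\le4U/\eta^2$. Since $\log(T/t_0)\le2\sqrt d$, integrating and using (\ref{eq:xi}) we obtain
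\begin{equation}\label{eq:final}
M(t_0)-M(T)\le C\eta^{-3}\log L=o(\log d).
\end{equation}

By Jensen's inequality and (\ref{eq:start}), $M(T)\le d^{-3/4}\E P(T,Y'_T)\le d^{-3/4}(d^{3/5}+1)/2\le1$. On the other hand, $|\ell(x)|\ge1$ for every $\ell\in\mathcal H$, so integration over $Z'$ gives $\E e^{-P(t_0,Y'_{t_0})}\le e^{-d/4}$. Hence $P(t_0,Y'_{t_0})\ge d^{7/8}$ with probability at least $\frac12$, and
\[
M(t_0)\ge\tfrac12\psi(d^{7/8})\ge\tfrac1{16}\log d-\tfrac12 .
\]
This contradicts (\ref{eq:final}).
\end{proof}

\section{Appendix}

Our results leave the following questions open.

\begin{Problem}
Is $\delta_{sep}(\BB^d)=2^{-d}\kappa_d$ for all $d\ge24$?
\end{Problem}

The conjectured value is $d^{-d/2+o(d)}$, far below the bound of Theorem~\ref{thm:high}. Theorem~\ref{thm:cube} does not refute it. However, the centers in any finite array of adjacent copies of that cube form a splittable set, so a proof for large $d$ cannot rest on successive cuts alone.

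\begin{Problem}
Find the largest $d$ for which (\ref{eq:main}) holds for all totally separable packings of balls of unit diameter.
\end{Problem}

By Theorem~\ref{thm:main} and \cite{BH}, the answer lies between $23$ and $206$. Finally, unlike (\ref{eq:BL}), Theorem~\ref{thm:main} uses only the minimal width of $K$, and it is not sharp for every convex body.

\begin{Problem}
Let $d\ge3$, and let $\square(K)$ be a parallelotope of least volume containing the convex body $K\subset\R^d$. Is $\delta_{sep}(K)=\vol(K)/\vol(\square(K))$?
\end{Problem}

\begin{thebibliography}{99}
\small

\bibitem{AHY} D. Alonso-Guti\'errez, M. A. Hern\'andez Cifre and J. Yepes Nicol\'as, Further inequalities for the (generalized) Wills functional, arXiv:1912.07993.

\bibitem{BH} U. Betke and M. Henk, Intrinsic volumes and lattice points of crosspolytopes, \emph{Monatsh. Math.} 115 (1993), 27--33.

\bibitem{Be} K. Bezdek, On contact numbers of locally separable unit sphere packings, arXiv:2010.05091.

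\bibitem{BL} K. Bezdek and Z. L\'angi, Bounds for totally separable translative packings in the plane, arXiv:1710.06886.

\bibitem{survey} K. Bezdek and Z. L\'angi, On separability in discrete geometry, arXiv:2407.20169.

\bibitem{BrHu} P. Br\"and\'en and J. Huh, Lorentzian polynomials, \emph{Ann. of Math.} 192 (2020), 821--891.

\bibitem{FeFe} G. Fejes T\'oth and L. Fejes T\'oth, On totally separable domains, \emph{Acta Math. Acad. Sci. Hungar.} 24 (1973), 229--232.

\bibitem{Ha75} H. Hadwiger, Das Wills'sche Funktional, \emph{Monatsh. Math.} 79 (1975), 213--221.

\bibitem{Ha79} H. Hadwiger, Gitterpunktanzahl im Simplex und Wills'sche Vermutung, \emph{Math. Ann.} 239 (1979), 271--288.

\bibitem{Ke} G. Kert\'esz, On totally separable packings of equal balls, \emph{Acta Math. Hungar.} 51 (1988), 363--364.

\bibitem{Oler} N. Oler, An inequality in the geometry of numbers, \emph{Acta Math.} 105 (1961), 19--48.

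\bibitem{Ov} T. Overhagen, Zur Gitterpunktanzahl konvexer K\"orper im 3-dimensionalen euklidischen Raum, \emph{Math. Ann.} 216 (1975), 217--224.

\bibitem{Vi} C. Villani, A short proof of the ``concavity of entropy power'', \emph{IEEE Trans. Inform. Theory} 46 (2000), 1695--1696.

\bibitem{Wi} J. M. Wills, Zur Gitterpunktanzahl konvexer Mengen, \emph{Elem. Math.} 28 (1973), 57--63.

\end{thebibliography}

\end{document}
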